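# The isometry group of a compact Lorentz manifold is Euclidean, PSL(2,ℝ) or arithmetic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that, up to finite index and a compact kernel, the isometry group of any closed Lorentz manifold is a closed group of Euclidean motions, $\mathrm{PSL}(2,\mathbb R)$, or a congruence arithmetic lattice of simplest type in $\mathrm{PO}(1,d)$. This removes the growth hypothesis from a theorem of Frances and determines, up to commensurability, which Kleinian groups occur in it.

## 1. Results

Throughout, $(M,g)$ is a smooth closed connected Lorentz manifold of dimension $n+1\ge3$. A continuous homomorphism is *proper* if it has compact kernel and closed image.

**Previous results.** After work of Zimmer [Zi] and Gromov [Gr], the Lie algebra of $\mathrm{Iso}(M,g)$ was determined by Adams–Stuck [AS] and Zeghib [Z1]. For the full group, Zeghib [Z2] treated groups with exactly two limit foliations, Piccione–Zeghib [PZ] treated manifolds with a somewhere timelike Killing field, and Frances [F3] treated dimension three. The strongest general result I know is the following.

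**Theorem (Frances [F, Theorem A]).** *If $\mathrm{Iso}(M,g)$ has a closed compactly generated subgroup of exponential growth, then it is virtually a compact extension of $\mathrm{PSL}(2,\mathbb R)$ or of a discrete subgroup of $\mathrm{PO}(1,d)$, $2\le d\le n$.*

Using Tessera [T], Frances deduced that finitely generated discrete subgroups are virtually nilpotent or contain a nonabelian free group. He left open whether $\mathrm{Iso}(M,g)$ is compactly generated, and asked which Kleinian groups occur. Zeghib [Z2, §1] noted that $\mathrm{Iso}(M,g)$ might a priori be an infinite discrete torsion group.

**New results.** Call $(F,q)$ *admissible* if $F\subset\mathbb R$ is a totally real number field and $q$ is a quadratic form on $F^{d+1}$, $d\ge2$, which is Lorentzian at the given place and definite at all others. A *congruence lattice of type $(F,q)$* is a lattice of $\mathrm{PO}(q)\cong\mathrm{PO}(1,d)$ containing, for some integer $m\ge1$, the image of
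$$\{A\in \mathrm{SO}(q,\mathcal O_F)\cap\mathrm{SO}^\circ(q): A\equiv1 \bmod m\}.$$

**Theorem 1.** *For every $(M,g)$, exactly one of the following holds.*

* **(E)** *An open finite-index subgroup of $\mathrm{Iso}(M,g)$ has a proper homomorphism to $\mathrm{Isom}(\mathbb R^{n-1})$.*
* **(S)** *$\mathrm{Iso}(M,g)$ is virtually a compact extension of $\mathrm{PSL}(2,\mathbb R)$.*
* **(A)** *$\mathrm{Iso}(M,g)$ has a proper homomorphism onto a congruence lattice of admissible type $(F,q)$, with $(d+1)[F:\mathbb Q]\le n+1$. The universal cover of $M$ is a warped product of $\mathbb R^{1,d}$ over a complete Riemannian manifold.*

*Conversely, every admissible $(F,q)$ with $(d+1)[F:\mathbb Q]\le n+1$ occurs in dimension $n+1$.*

**Corollary 2.**

1. *$\mathrm{Iso}(M,g)$ is compactly generated and virtually has a proper homomorphism to $\mathrm O(1,n)$.*
2. *Every discrete subgroup, finitely generated or not, is virtually $\mathbb Z^a$ with $a\le n-1$ or contains a nonabelian free group.*
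3. *Every subgroup is virtually solvable or contains a nonabelian free group.*

Sections 3–6 prove (E) unless there are at least three limit directions on a certain invariant submanifold. Sections 7–8 treat the remaining case.

## 2. Notation and quoted results

Assume $\mathrm{Iso}(M,g)$ is noncompact. We write $G$ for an open finite-index subgroup, which we shrink finitely many times. It acts freely and properly on the bundle $\hat M$ of linear isometries $y:\mathbb R^{1,n}\to T_xM$. Fix a smooth unit timelike field $T$, defined up to sign, and measure lengths with the Riemannian metric $g+2g(T,\cdot)^2$.

Write $\mathbb R^{1,n}=\mathbb Re_+\oplus\mathbb E\oplus\mathbb Re_-$, with $e_\pm$ null, $\langle e_+,e_-\rangle=1$ and $\mathbb E\perp e_\pm$. Put $(a\wedge b)c=\langle a,c\rangle b-\langle b,c\rangle a$, and $n_v=e_+\wedge v$ for $v\in\mathbb E$. The $n_v$ form the Lie algebra $\mathfrak n$ of a group $\mathsf N$. Let $\mathsf A$ be the group of boosts $a_se_\pm=e^{\pm s}e_\pm$, and let $\mathfrak p\subset\mathfrak o(1,n)$ be the stabilizer of $\mathbb Re_+$.

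**(Z)** [Z2, Theorem 1.2]. Every divergent sequence of isometries has a subsequence $(f_j)$ and a Lipschitz null line field $\ell$ with the following properties. The limits of vectors $v_j$ with $Df_j(v_j)$ bounded form $\ell^\perp$, and $\ell^\perp$ is tangent to a totally geodesic foliation.

In particular $\ell$ is parallel along $\ell^\perp$. Applying (Z) to further subsequences and using the Cartan decomposition shows that $f_j^*T\to\ell$ uniformly in $\mathbb P(TM)$. Let $\mathcal L$ be the set of these *limit fields*. It is invariant under isometries and is unchanged on passing to $G$.

**(G)** [Gr], [F, Theorems 4.2, 5.2]. There is a smooth $\mathrm O(1,n)$-equivariant map $\kappa$ from $\hat M$ to a finite-dimensional algebraic representation, invariant under local isometries. Where its rank is locally constant, the components of its fibres are the orbits of the lifted local Killing fields. On a dense open set $M^{reg}\subset M$ there is also a smooth map $\bar\kappa$ of locally constant rank whose fibre components are the orbits of local Killing fields. Both $M^{reg}$ and $\bar\kappa$ are invariant under local isometries.

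**(F1)** [F, Corollary 3.9]. Under the hypothesis of Frances's theorem, $\{\ell(x):\ell\in\mathcal L\}$ is infinite for every $x\in M$.

**(F2)** [F, Proposition 6.2, Lemma 6.5]. Let $\Sigma$ be a compact locally homogeneous Lorentz manifold whose isotropy algebra contains $\mathfrak o(1,2)$. Then $\tilde\Sigma=(N\times X,\ g_N+w^2g_X)$, where $N$ is homogeneous Riemannian, $w$ is a positive function on $N$, and $X$ is Lorentzian of constant curvature and dimension at least $3$. Local isometries preserve the two foliations. The isometries of $N$ that multiply $w$ by a constant act transitively.

**(K)** [Kl], [F, §6.3.1], [AH, Proposition 4.1]. A compact manifold locally isometric to the product of anti-de Sitter space and a homogeneous Riemannian manifold is complete.

**(Au)** Auslander's theorem [R, Theorem 8.24]. If $\Gamma$ is a discrete subgroup and $J$ a closed connected solvable normal subgroup of a Lie group, then $(\overline{\Gamma J})^\circ$ is solvable.

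## 3. Two ways to produce homomorphisms

**Lemma 3.** *Let $C$ be compact and connected. If $G$ acts properly on $C\times\mathbb R$, mapping fibres increasingly to fibres, then $G$ has a proper homomorphism to $\mathrm{Isom}(\mathbb R)$.*

*Proof.* Let $\sigma$ be the zero section. By properness and connectedness, some $f\in G$ has $f\sigma>\sigma$. Then $f^j\sigma\ge f\sigma$ for $j\ge1$, so $\langle f\rangle$ is infinite and discrete. Hence $f^{\pm j}\sigma\to\pm\infty$, and $\langle f\rangle$ acts cocompactly on $C\times\mathbb R$. So $\langle f\rangle$ is cocompact in $G$, and the structure theorem for two-ended groups [Ho] applies. ∎

The next lemma is a variant of the syndetic hull of Fried–Goldman [FG]. Let $\mathbf L$ be a real linear algebraic group whose semisimple Levi subgroups are compact. Its elements with only positive eigenvalues form a connected, triangularizable, cocompact normal subgroup $B$.

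**Lemma 4.** *For every closed $D\subset\mathbf L$ there is a connected closed subgroup $B_D\subset B$ such that $D$ and $B_D$ are both cocompact in $\overline{DB_D}$. It lies in the Zariski closure of $D$ and is normalized by the normalizer of $D$.*

*Proof.* We may replace $D$ by canonically defined closed cocompact subgroups. Let $\mathbf D$ be the topological identity component of its Zariski closure, and assume $D\subset\mathbf D$.

The group $D^\circ$ is normal in $\mathbf D$, and $D$ has dense image in the compact group $\mathbf D/\mathrm{Rad}\,\mathbf D$. By (Au), $\mathbf D/D^\circ$ is solvable. So $D^\circ$ contains a Levi subgroup of $\mathbf D$, and $D\cap\mathrm{Rad}\,\mathbf D$ is cocompact in $D$. We may therefore assume that $\mathbf D$ is solvable.

The group $U=[\mathbf D,\mathbf D]$ is unipotent, and $D\cap U$ is Zariski dense in it, hence cocompact. So $DU/U$ is closed in $\mathbf D/U$, which is the product of a compact torus and the vector group $(B\cap\mathbf D)/U$. Project $DU/U$ to the vector group, and let $B_D\subset B$ be the preimage of its linear span. ∎

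**Proposition 5.** *Let $\mathfrak l$ be a Lie algebra of vector fields on a connected manifold $Y$, with $\mathfrak l\to T_yY$ bijective for all $y$. Let $\mathfrak j$ be a solvable ideal consisting of complete fields. Let $\mathfrak h\subset\mathfrak j$ be a subalgebra whose elements have only real eigenvalues on $\mathfrak l$, and whose simply connected group $H$ acts freely and properly.*

*Suppose a Lie group $G$ acts freely and properly on $Y$, preserving every field in $\mathfrak l$ and a probability measure on $Y/H$. Then an open finite-index subgroup of $G$ acts properly, cocompactly and isometrically on a connected subquotient of $H$ with a left-invariant Riemannian metric.*

*Proof.* **Step 1: a complete orbit closure.** We argue as in Molino's theory [Mo]. Take the measure ergodic, and choose $y$ such that $GyH$ is dense in the preimage of its support. The group $J$ of $\mathfrak j$ acts globally. Put $Y'=\overline{GyJ}$.

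Write $y\cdot a$ for the local right action integrating $\mathfrak l$. If it is defined for $a$ in a ball about $1$, then so is
$$(fyj)\cdot a=f(y\cdot a)(a^{-1}ja),\qquad f\in G,\ j\in J.$$
Thus a smaller ball acts at all points of $Y'$. The formula shows that $y\cdot a\in Y'$ implies $Y'\cdot a\subset Y'$, and that $y\cdot a\in GyJ$ implies $y\cdot a^{-1}\in GyJ$. So $\{a:y\cdot a\in Y'\}$ is a closed local subgroup. By Cartan's theorem, $Y'$ is a submanifold on which a subalgebra $\mathfrak l'\supset\mathfrak j$ is a complete parallelism.

The group $G$ permutes the components of $Y'$ transitively and the measure is finite, so there are finitely many. After shrinking $G$ we may assume
$$Y=\Gamma\backslash L,\qquad G=\tilde G/\Gamma,\qquad \overline{\tilde GJ}=L,$$
where $L$ is connected and simply connected, $\Gamma$ is discrete, and $\tilde G\subset N_L(\Gamma)$ is closed.

The subgroup $\overline{\Gamma J}$ is normalized by $\tilde GJ$, so it is normal. The quotient group has a probability measure invariant under a dense subgroup, so it is compact. By (Au), the Levi subgroups of $L$ are compact.

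**Step 2: hulls.** By the theorems of Malcev and Goto, $L$ has a faithful linear representation with closed image. Let $\mathbf L$ be its Zariski closure divided by the maximal compact central subgroup. The map $L\to\mathbf L$ is proper. The elliptic Jordan part of an element of $\mathfrak h$ centralizes $L$, so $H$ maps into $B$. Replace $\Gamma$, $\tilde G$ and $H$ by their images.

Put $Q=\overline{\tilde GB_{\tilde G}}$. Normalizers of connected subgroups are algebraic, so the Zariski closure of $\tilde G$ normalizes both $B_\Gamma$ and $B_{\tilde G}$. The group $B_\Gamma$ is bounded modulo $B_{\tilde G}$, hence contained in it.

**Step 3: $H'=B_{\tilde G}/B_\Gamma$ is a subquotient of $H$.** We adapt the recurrence proof of Borel density. Connected triangular groups are definable in the o-minimal structure $\mathbb R_{\exp}$ [W]. By definable choice [vdD, Ch. 6], $\mathcal Z=B_\Gamma\backslash\mathbf L/H$ is identified with a definable set. The group $Q$ acts on it in a Borel way, and one-parameter subgroups of $B_{\tilde G}$ act definably.

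A point of $\Gamma\backslash L/H$ determines an orbit in $\mathcal Z$ of the compact group $\overline{\Gamma B_\Gamma}/B_\Gamma$. Integrating the invariant probabilities on these orbits gives a $\tilde G$-invariant probability on $\mathcal Z$. As $Q$ is amenable and $Q/\tilde G$ is compact, averaging over $Q/\tilde G$ gives a $Q$-invariant probability $\nu$.

Let $\phi^t$ be a one-parameter subgroup of $B_{\tilde G}$ and let $O\subset\mathcal Z$ be definable. By o-minimality, $1_O(\phi^tz)$ is eventually constant for every $z$. Hence
$$\nu(O\,\triangle\,\phi^{-s}O)=\lim_{t\to\infty}\int|1_O(\phi^tz)-1_O(\phi^{t+s}z)|\,d\nu=0.$$
Countably many such sets $O$ separate points. So the flow, and therefore $B_{\tilde G}$, fixes almost every point. Thus $B_{\tilde G}\subset B_\Gamma\, aHa^{-1}$ for some $a\in\mathbf L$, and $H'$ is a quotient of $B_{\tilde G}\cap aHa^{-1}$.

**Step 4: the action.** The group $H'$ is simply connected, solvable and cocompact in $Q/B_\Gamma$. So $Q/B_\Gamma=H'\rtimes C$ for a maximal compact subgroup $C$, which we choose to contain the image of $\Gamma$. This group acts properly and isometrically on $H'$ for a suitable left-invariant metric, and $\tilde G$ acts cocompactly.

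The fixed set of $\Gamma$ is a connected subgroup of $H'$. It is $\tilde G$-invariant, hence cocompact, hence all of $H'$. So $G$ acts on $H'$. The action is proper because $\Gamma$ is cocompact in $\overline{\Gamma B_\Gamma}$. ∎

## 4. An invariant locally homogeneous submanifold

Let $p$ be the maximal rank of $\kappa$. By the Sard–Federer theorem, the points of smaller rank have an image of zero $p$-dimensional Hausdorff measure. So the fibre of $\kappa$ through almost every point of rank $p$ is a closed submanifold consisting of points of rank $p$. This use of Sard's theorem comes from [F, §5.2].

Choose a small open set in $M^{reg}$ over which $\kappa$ has rank $p$ and which $\bar\kappa$ submerses onto a manifold $D$. Saturate it under local isometries. Dividing the Lorentz volume by a volume on $D$ gives smooth positive measures on the fibres. These are invariant under local isometries, and almost all are finite. In a fibre of finite measure, each component has a finite orbit under $G$.

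Choosing generically and shrinking $G$, we obtain:

* a connected $G$-invariant orbit $\Sigma\subset M^{reg}$ of the local Killing fields, with a smooth probability $\mu$ invariant under $G$ and these fields;
* a $G$-invariant component $Y$ of a fibre $\kappa^{-1}(\omega)$, closed in $\hat M$, which is a principal $H$-bundle over $\Sigma$. Here $H$ is an open subgroup of the algebraic group $\mathrm{Stab}(\omega)$.

The connection and solder forms identify every $T_yY$ with one subspace $\mathfrak l\subset\mathfrak o(1,n)\ltimes\mathbb R^{1,n}$. By local homogeneity, the corresponding vector fields on $Y$ form a Lie algebra, and $G$ preserves each of them. Its bracket agrees with that of $\mathfrak o(1,n)\ltimes\mathbb R^{1,n}$ when one argument is in $\mathfrak h$. The translation parts of the two brackets always agree.

The isotropy preserves $\bar\kappa$, so it acts trivially on $TM/T\Sigma$. That is,
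$$y(\mathfrak h\cdot\mathbb R^{1,n})\subset T\Sigma\qquad(y\in Y).\tag{1}$$
The group $H$ is noncompact, since otherwise $G$ would act properly on $Y$ preserving a finite measure.

Suppose $H$ contains a conjugate of $\mathsf A$, say $\mathsf A$ itself. Orbits of $\mathsf N$ in a representation are closed, so the Iwasawa decomposition shows that $\mathrm O(1,n)\omega$ is closed. Hence $\Sigma$ is compact, as in [F, §5.2]. If $H/\mathsf A$ is compact, Lemma 3 applied to $Y\to Y/\mathsf A$ gives (E). Otherwise $\mathfrak h$ contains a root vector for $\mathsf A$. A vector of weight zero killed by a root vector is killed by the corresponding $\mathfrak{sl}_2$, so $\mathfrak h\supset\mathfrak o(1,2)$. By (1), $\Sigma$ is then Lorentzian.

Two cases remain.

* **Unipotent isotropy.** $H$ contains no conjugate of $\mathsf A$. After conjugation, its unipotent radical is $U=\exp\{n_v:v\in E_0\}$ with $0\ne E_0\subset\mathbb E$. The quotient $H/U$ is compact, and $H$ preserves $\pm e_+$.
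* **Semisimple isotropy.** $\Sigma$ satisfies the hypotheses of (F2).

## 5. Unipotent isotropy implies (E)

Here $\Sigma$ may be noncompact or degenerate. Put $r=\dim E_0\le n-1$.

### 5.1. A complete subalgebra

Let $\ell$ be the limit field of $(f_j)$. As $\mu$ is finite, every nonempty open subset of $\Sigma$ contains points $x_j$ such that $f_jx_j$ stays in a compact subset of $\Sigma$. Since $G$ preserves the field $\pm ye_+$, (Z) gives $ye_+\in\ell$ on a dense subset of $Y$, hence everywhere.

Let $\mathfrak l_0$ consist of the elements of $\mathfrak l$ with translation part in $e_+^\perp$. Since $\ell$ is parallel along $\ell^\perp$, we have $\mathfrak l_0\subset\mathfrak p\ltimes e_+^\perp$. So $\mathfrak l_0$ is a subalgebra of codimension at most one. Put $\mathfrak v=\mathfrak l\cap(\mathfrak n\oplus\mathbb Re_+)$. Then $\dim\mathfrak v/\mathfrak u\le1$ and
$$[\mathfrak u,\mathfrak l_0]\subset\mathfrak v,\qquad[\mathfrak u,\mathfrak v]=0.\tag{2}$$

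Let $\Psi=(m,\psi)\in\mathbb R_{>0}\times\mathbb E$ be the upper half-space coordinates of $y^{-1}T\in\mathbb H^n$:
$$m=\frac1{|g(ye_+,T)|},\qquad\langle\psi,x\rangle=\frac{g(yx,T)}{g(ye_+,T)}\quad(x\in\mathbb E).$$

**Lemma 6.** *The map $\Psi:Y\to\mathbb R\times\mathbb E$ is proper. Moreover $|\xi\Psi|\le C_\xi|\Psi|$ for $\xi\in\mathfrak l_0$, and $|\xi\Psi|\le C_\xi$ for $\xi\in\mathfrak v$. In particular all fields in $\mathfrak l_0$ are complete.*

*Proof.* The map $\Psi$ is proper into $\mathbb H^n$ because $Y$ is closed. So for the first claim it suffices to bound $m$ below.

If $m(y_j)\to0$, move the frames $y_j$ by elements of $\mathsf{AN}$ into the compact set $\{\Psi=(1,0)\}\subset\hat M$. This gives $s_j\to+\infty$ and $\nu_j\in\mathsf N$ with $a_{s_j}\nu_j\omega$ bounded. Since $\omega$ is killed by some $n_v\ne0$, it has only nonnegative $\mathsf A$-weights. Hence $\nu_j\omega$ converges to the weight-zero part of $\omega$. As $\mathsf N\omega$ is closed, a conjugate of $\mathsf A$ fixes $\omega$, a contradiction.

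The $\mathfrak p$-part of $\xi$ acts on the half-space by an affine vector field, which is constant for elements of $\mathfrak n$. The translation part $x$ moves $\Psi$ at Euclidean speed $m|\nabla_{yx}T|\le Cm|yx|$. Finally $m|ye_+|=\sqrt2$, and $m|yx|\le C|\Psi|$ for fixed $x\in\mathbb E$. ∎

Let $\mathfrak c$ be the largest ideal of $\mathfrak l$ contained in $\mathfrak l_0$. Suppose $\mathfrak u\subset\mathfrak c$. By (2), $(\mathrm{ad}\,u)^2=0$ on $\mathfrak c$ for $u\in\mathfrak u$. By Jacobson–Morozov, $\mathfrak u$ lies in the radical $\mathfrak j$ of $\mathfrak c$. Proposition 5, applied to $\mathfrak j$ and $U$, gives (E).

### 5.2. The case $\mathfrak u\not\subset\mathfrak c$

By Lie's classification of codimension-one subalgebras, and since $\mathfrak u$ is ad-nilpotent, $\mathfrak l/\mathfrak c\cong\mathfrak{sl}_2(\mathbb R)$ and $\mathfrak l_0/\mathfrak c$ is a Borel subalgebra. Both $\mathfrak u$ and $\mathfrak v$ map onto its nilpotent line $\mathbb R\mathsf E$.

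Choose $W\in\mathfrak l$ with $W\equiv e_-+e_-\wedge\beta$ modulo $\mathfrak p\ltimes e_+^\perp$, where $\beta\in\mathbb E$. Scale $\mathsf E$ so that $[\mathsf E,[\mathsf E,W]]=-2\mathsf E$ in $\mathfrak l/\mathfrak c$. For $v,v'\in E_0$, direct computation gives
$$[n_v,[n_{v'},W]]=-\langle v,v'\rangle(e_++n_\beta)+\langle v,\beta\rangle n_{v'}+\langle v',\beta\rangle n_v.\tag{3}$$

Write $n_v\mapsto\lambda(v)\mathsf E$. Take $v_0\in E_0$ orthogonal to $\ker\lambda$ with $\lambda(v_0)=1$, and a basis $v_1,\dots,v_{r-1}$ of $\ker\lambda$. Put
$$u_i=n_{v_i},\qquad \delta=\mathrm{ad}\,u_0,\qquad P=\delta W,\qquad Z'=\delta^2W,\qquad Z=Z'+2u_0 .$$
Then $Z\in\mathfrak v\cap\mathfrak c$ and $Z\notin\mathfrak u$. We claim that
$$[u_0,P]=Z-2u_0,\qquad[u_i,P]=-u_i\ \ (i\ge1),\qquad[P,Z]=0.\tag{4}$$

The first relation is the definition of $Z$. If $r\ge2$, then (3) with $v=v'=v_1$ gives $e_++n_\beta\in\mathfrak c$. Reducing (3) modulo $\mathfrak c$ then gives $\lambda=-\langle\cdot,\beta\rangle$, and the second relation follows. For the third, $[W,P]\equiv2W$ modulo $\mathfrak l_0$, and $\delta^2\mathfrak l_0=0$. Applying $\delta^2$ gives $[P,Z']=2Z'$, hence $[P,Z]=0$.

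**We show that $r=1$.** Let $b_0,\dots,b_{r-1}$ be the coordinates, in the basis $(v_i)$, of the projection of $-\psi$ to $E_0$. Then $u_ib_j=\delta_{ij}$, so $\{b=0\}\cong Y/U$.

Lift $\mu$ to $Y/U$. By local homogeneity, $\mu\otimes du$ is a constant multiple of the volume of the parallelism. The fields $P$, $Z$ and $u_i$ preserve this volume because they lie in $[\mathfrak l,\mathfrak l]$ or are ad-nilpotent, or are sums of such elements. Set
$$\bar P=P-\sum(Pb_i)u_i,\qquad\bar Z=Z-\sum(Zb_i)u_i,\qquad q=Zb_0,\qquad p=Pb_0 .$$
The fields $\bar P,\bar Z$ are tangent to the level sets of $b$. The function $q$ is bounded and $U$-invariant. From (4),
$$\mathrm{div}\,\bar P=-\sum[u_i,P]b_i=r+1-q,\qquad\mathrm{div}\,\bar Z=0,\qquad\bar Zp=\bar Pq-q(q-2).$$
Consequently
$$\mathrm{div}(q\bar P-p\bar Z)=(r-1)q.$$

By Lemma 6, the derivatives of $\Psi$ along $\bar P$ and $q\bar P-p\bar Z$ are $O(|\Psi|)$, so both fields are complete. Their divergences are bounded, so they integrate to zero on $Y/U$. Thus $\int q\,d\mu=r+1$ and $(r-1)\int q\,d\mu=0$, whence $r=1$.

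**We show that $\mathbb RZ$ is an ideal.** Now $\delta\mathfrak c\subset\mathfrak v\cap\mathfrak c=\mathbb RZ$. For $\xi\in\mathfrak c$,
$$0=\delta^2[W,\xi]=[Z',\xi]+2[P,\delta\xi]=[Z',\xi].$$
So the centralizer $\mathfrak z$ of $\mathfrak c$ is an ideal not contained in $\mathfrak c$, and $\mathfrak l=\mathfrak z+\mathfrak c$. We have $[Z,\mathfrak z]=0$ and $[Z,\mathfrak c]=\delta\mathfrak c\subset\mathbb RZ$.

**We show that the flow of $Z$ is proper, with quotient of finite volume.** By Birkhoff's theorem on $Y/U$, $b_0(y\exp tZ)/t$ tends almost everywhere to a limit $\bar q(y)$ as $t\to\pm\infty$. The other coordinates of $\Psi$ descend to $Y/U$ and have bounded $Z$-derivative. By Birkhoff's theorem and recurrence they are $o(t)$.

Hence $\{\bar q=0\}$ agrees almost everywhere with
$$Y_0=\{y:|\Psi(y\exp tZ)|=o(t)\}.$$
By Lemma 6 and (4), $Y_0$ is invariant under the flows of $P$, $Z$ and $u_0$, hence under that of $\bar P$. Therefore
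$$0=\int_{Y_0/U}(2-q)\,d\mu=\int_{Y_0/U}(2-\bar q)\,d\mu=2\mu(Y_0/U).$$

So along almost every orbit, $b_0$ runs from one end of $\mathbb R$ to the other. Suppose $y_j$ and $y_j\exp t_jZ$ both converge, with $|t_j|\to\infty$. Take such an orbit through a point $y=y_j\cdot a_j$ with $a_j$ small. As $\mathbb RZ$ is an ideal, $(y_j\exp t_jZ)\cdot a_j=y\exp t_j'Z$ with $|t_j'|\to\infty$. These points are bounded, a contradiction. So the flow is proper.

Almost every orbit spends time at least $2/\sup|q|$ in the finite-volume set $\{|b_0|\le1\}$. So the quotient has finite volume. Proposition 5 with $\mathfrak h=\mathfrak j=\mathbb RZ$ gives (E).

## 6. Semisimple isotropy

Write $\tilde\Sigma=N\times X$ as in (F2), with $\dim X=r+2$. Let $\mathcal X$ be the foliation of $\Sigma$ by the images of $X$. By local homogeneity its leaves all have the same curvature $K$, and $w$ is constant if $K\ne0$. For fields tangent to $\mathcal X$, the divergence on $\Sigma$ equals the leafwise divergence. We may take $T$ tangent to $\mathcal X$ along $\Sigma$.

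The orthogonal of $T\mathcal X$ in $TM|_\Sigma$ is spacelike and invariant. So every $\ell\in\mathcal L$ is tangent to $\mathcal X$ along $\Sigma$, and parallel along $N$. It therefore comes from a null line field on $X$ with totally geodesic orthogonal.

### 6.1. An integral formula

In §§6.1–6.2, $\nabla$ and orthogonals are taken in the leaves of $\mathcal X$.

**Lemma 7.** *Either $K=0$ and every limit field is parallel on $X$, or $K<0$ and $r=1$.*

*Proof.* Let $\ell$ be a limit field. Locally the leaves of $\ell^\perp$ are the zero sets of a Lipschitz family of functions $\phi_u$ with
$$\mathrm{Hess}\,\phi_u=-K\phi_u\,g,\qquad g(\nabla\phi_u,\nabla\phi_u)=-K\phi_u^2 .$$
Here $u$ parametrizes a transversal, and $V=\nabla\phi_u$ spans $\ell$ and is parallel along the leaf. For almost every $u$, the derivative $\dot\phi_u$ in $u$ exists. It is bounded away from $0$ on the leaf, because the foliation is Lipschitz.

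Differentiating the second equation gives $\nabla\dot\phi_u\in\ell^\perp$ on the leaf. Let $\beta\perp T$ be the field congruent to $\nabla\log|\dot\phi_u|$ modulo $\ell$. It does not depend on the local choices. It is measurable, smooth along almost every leaf, and bounded together with its leafwise derivatives. The first equation gives
$$\nabla_\zeta\beta\equiv-K\zeta-g(\beta,\zeta)\beta\pmod\ell\qquad(\zeta\in\ell^\perp).$$

The volume is $|\dot\phi_u|\,du$ times a parallel volume on the leaves. So a field $\zeta$ tangent to $\ell^\perp$, with the regularity of $\beta$, has divergence
$$\mathrm{div}\,\zeta=\mathrm{tr}(\nabla\zeta|_{\ell^\perp})+g(\beta,\zeta),$$
and its integral over $\Sigma$ is zero.

Put $s=g(\beta,\beta)\ge0$, and write $\nabla_V\beta=qV$ and $\nabla_\beta\beta=-(K+s)\beta+pV$. Then
$$\mathrm{div}\,\beta=q-rK,\qquad \beta s=-2(K+s)s,\qquad Vs=0.$$
The curvature identity $R(\beta,V)\beta=-KsV$ reads $\beta q+q^2+(K+s)q-Vp=-Ks$. Combining these,
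$$\mathrm{div}\big(pV-(q+s+(r+1)K)\beta\big)=2s^2+(r+3)Ks+r(r+1)K^2 .$$

The right side has integral zero, so $K>0$ is impossible. If $K=0$ then $s=0$, so $\nabla\dot\phi_u$ is proportional to $\nabla\phi_u$, and $\ell$ is parallel. If $K<0$, the discriminant in $s$ is $-(7r+9)(r-1)K^2$. This forces $r=1$, and $s=-K$ almost everywhere. ∎

### 6.2. Negative curvature

Scale so that $K=-1$. By (K), $X$ is the group $\widetilde{\mathrm{SL}}(2,\mathbb R)$ with a bi-invariant metric. Its left- and right-invariant fields are the parallel fields of the connections $\nabla^\pm_\zeta\eta=\nabla_\zeta\eta\pm\zeta\times\eta$.

**Lemma 8.** *Two limit fields $\ell_1,\ell_2$ that differ on $X$ are both left-invariant or both right-invariant.*

*Proof.* On $\Omega=\{\ell_1\ne\ell_2\}$, the line field $\ell_1^\perp\cap\ell_2^\perp$ is spacelike and geodesic. Its geodesics are complete and stay in $\Omega$, since both $\ell_i$ are parallel along them.

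Use bi-Lipschitz coordinates $(u_1,u_2,t)$, with $t$ the arc length. Up to a factor independent of $t$, the volume density is $|\dot\phi_{u_1}\dot\phi_{u_2}|$. Since $s=1$, we have $\beta_i\equiv\epsilon_i\partial_t$ modulo $\ell_i$, with a sign $\epsilon_i$ depending only on $u_i$.

The field $\epsilon_1\partial_t$ defines a measurable flow on the corresponding subset of $\Sigma$, with Jacobian $e^{(1+\epsilon_1\epsilon_2)t}$. Finiteness of the volume gives $\epsilon_1=-\epsilon_2$ almost everywhere. So both signs are locally constant.

For a section $V$ of a null line field $\ell$, we have $\zeta\times V\equiv g(\zeta,V)\,\mathbf n(\ell)$ modulo $\ell$, where $\mathbf n(\ell)$ is a unit vector of $\ell^\perp/\ell$. By antisymmetry, $\mathbf n(\ell_1)$ and $\mathbf n(\ell_2)$ correspond to opposite multiples of $\partial_t$. Differentiating $V=\nabla\phi_u$ gives $\nabla_\zeta V\equiv-g(\zeta,V)\beta$.

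Hence, on each component of $\Omega$, both fields are parallel for the same connection $\nabla^\pm$. They cannot merge at a boundary point, so $\Omega=X$. ∎

### 6.3. Zero curvature

**Lemma 9.** *If $K=0$, the developing map $X\to\mathbb R^{1,r+1}$ is bijective.*

*Proof.* **Convexity.** We adapt Carrière's argument [C]. Call a subset of $X$ convex if it develops bijectively onto a convex set. The developing map is injective on the union of two convex open sets that meet.

The Riemannian metric induced from $\Sigma$ on $X$ is complete. Exponentiating its tangent balls of a small fixed radius $\varepsilon$ gives convex sets $\mathcal E(x)$ of bounded diameter. They develop to ellipsoids with semi-axes $\varepsilon(\lambda,1,\dots,1,\lambda^{-1})$. So each contains a round codimension-one disc $\Delta(x)$ of radius $\varepsilon$, centred at $x$ and orthogonal to the shortest axis.

Let $C\subset X$ be convex and open, identified with its image. Assume the image is bounded, has $C^1$ boundary and contains $0$. Call $p\in\partial C$ *missing* if $x_s=sp$ has no limit in $X$ as $s\uparrow1$. In that case $x_s$ leaves every compact set. The missing points form a closed set.

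Let $p$ be missing and let $\Pi$ be the tangent hyperplane at $p$. No limit of the ellipsoids $\mathcal E(x_s)$ meets $C$, since otherwise a subsequence of the $x_s$ would be bounded. So $\lambda\to\infty$ and the hyperplanes of the discs $\Delta(x_s)$ converge to $\Pi$.

Fix $s_0$ near $1$, and take $p'\in\Pi\cap\bar C$ close to $p$. For $s\ge s_0$, the points of $\Delta(x_s)$ developing into $\mathbb Rp'$ form a continuous path starting in $C$. This path stays on the geodesic from $0$ towards $p'$. It leaves every compact set while its development tends to $p'$. So $p'$ is missing. By connectedness, the whole face $\Pi\cap\bar C$ is missing.

Now let $[a,b]$ and $[b,c]$ be geodesic segments in $X$, and let $c_t$ run from $b$ to $c$. For small $\eta$, try to lift the closed $\eta$-neighbourhood of the developed triangle $abc_t$. At the first failure, that neighbourhood has a missing face. But every face meets one of the closed $\eta$-balls about $a$, $b$, $c_t$, and these balls lift. So there is no failure. Any two points of $X$ are therefore joined by a geodesic, and $X$ is convex.

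**Surjectivity.** Every point of $\partial X$ is the centre of a limit disc contained in $\bar X$, hence in $\partial X$. So if $X$ is not the whole space, it is a half-space or a slab, and $\pi_1(\Sigma)$ preserves an affine hyperplane $\Pi$. We exclude this by a foliated version of a theorem of Goldman–Hirsch [GH].

By a partition of unity, there is a smooth field $W$ on $\Sigma$, tangent to $\mathcal X$, such that $x+W\in\Pi$ in the developed leaves. For small $t$, the map $x\mapsto x+tW$ is a diffeomorphism of $\Sigma$ with Jacobian $\det(1+t\nabla W|_{T\mathcal X})$. So the polynomial $\int_\Sigma\det(1+t\nabla W|_{T\mathcal X})$ is constantly equal to $\mathrm{vol}\,\Sigma$. But the integrand vanishes at $t=1$, a contradiction. ∎

### 6.4. One or two limit fields on $\Sigma$

We show that (E) holds in these cases.

*Two fields.* By Lemmas 7 and 8 they are everywhere distinct. We may assume $G$ preserves each. Then $G$ acts properly on $(\ell_1\setminus0)/\pm1\cong\Sigma\times\mathbb R$, and Lemma 3 applies.

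*One field $\ell$, with $K<0$.* The null lines of $T\mathcal X$ other than $\ell$ form a bundle with fibre $\mathbb R$. As $f\to\infty$, both $f^*T$ and $f_*T$ tend to $\ell$. By the Cartan decomposition, $G$ acts properly on this bundle. Apply Lemma 3 over a component of its orientation cover.

*One field $\ell$, with $K=0$.* Let $L$ be the group of isometries of $\tilde\Sigma$ preserving $\ell$. By (F2) and Lemma 9 it is transitive. Its isotropy is an extension of a compact group by the subgroup $\mathsf{AN}$ of $\mathrm O(1,r+1)$. Apply Proposition 5 to the image of $G$ acting on a component of $\pi_1(\Sigma)\backslash L$, with $H=\mathsf{AN}$ and $J=\mathsf{AN}\ltimes\mathbb R^{1,r+1}$.

The resulting subquotient is either a vector group of dimension at most $r\le n-1$, or has exponential growth. In the second case $G$ would be compactly generated of exponential growth, contradicting (F1).

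## 7. At least three limit fields on $\Sigma$

By Lemmas 7–9, we may regard $X$ as a Lie group on which all limit fields are left-invariant. They span a Lorentzian subspace $\mathbb V\cong\mathbb R^{1,d}$ of its Lie algebra, with $d\ge2$. Let $\xi(\ell)\subset\mathbb V$ be the line defined by $\ell\in\mathcal L$, and put $\Xi=\xi(\mathcal L)$.

An *adapted frame* at $x\in M$ is a linear isometric embedding $e:\mathbb V\to T_xM$ with $e(\xi(\ell))=\ell(x)$ for all $\ell\in\mathcal L$. Such frames exist along $\Sigma$. They are unique up to sign, since an isometry fixing at least three null lines that span $\mathbb V$ is $\pm1$.

Thus $\rho(f)=\pm e_{fx}^{-1}\,Df\,e_x$ is independent of $x\in\Sigma$. It defines a proper homomorphism $\rho:G\to\mathrm{PO}(\mathbb V)$ whose image has limit set $\Xi$. A closed group with at least three limit points contains a discrete free semigroup of rank two. So Frances's theorem and (F1) apply, and $G$ is not amenable. As $\Xi$ spans $\mathbb V$, the Zariski closure of $\rho(G)$ contains $\mathrm{PO}(\mathbb V)^\circ$. In particular $\Xi$ is Zariski dense in the null cone.

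*The set of all adapted frames is compact.* Indeed, along a divergent sequence of frames over points $x_j\to x$, the Cartan decomposition shows that, after extraction, all null lines of $\mathbb V$ but one have the same limit. The limit fields would then take at most two values at $x$, contrary to (F1).

Let $S_c$ be the simply connected group with Lie algebra $\mathbb V$, bracket $c\,v\times v'$, and bi-invariant metric $\langle\,,\rangle$. We require $c=0$ unless $d=2$. A *plate* is an immersion $S_c\to M$ whose left-trivialized differential is everywhere an adapted frame. There are plates in $\Sigma$.

**Proposition 10.** *The plates form a smooth foliation of $M$. Locally $g$ is a warped product with these fibres over a Riemannian base. The parameter $c$ vanishes everywhere or nowhere.*

*Proof.* We use twice the following observation. A bilinear form $B$ on $\mathbb V$ with $B(\xi^\perp,\xi)=0$ for all $\xi\in\Xi$ is a multiple of $\langle\,,\rangle$. Indeed, by Zariski density every null vector is an eigenvector of the associated endomorphism.

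**The union of the plates is closed.** Each $\ell$ is parallel along $\ell^\perp$, so the observation shows that plates are umbilic:
$$\nabla_{e(v)}e(v')=\tfrac c2\,e(v\times v')+\langle v,v'\rangle\nu,$$
with $\nu$ normal. Take $v'\in\xi(\ell)$ and $\langle v,v'\rangle=1$. The Lipschitz constant of $\ell$ then bounds $c^2/4+g(\nu,\nu)$, uniformly over all plates.

The Codazzi equation expresses $\nabla\nu$ in terms of $e$, $\nu$ and the curvature of $M$. So plates have uniformly bounded derivatives of every order, and any sequence of plates subconverges to a plate.

**The union is open.** By the same bounds, the normal exponential map of a plate $S$ is a local diffeomorphism on a tube $\pi:\mathcal T\to S$ of constant radius. Pull everything back to $\mathcal T$.

Normal geodesics lie in leaves of every $\ell^\perp$. So parallel transport along them extends $e$ to a smooth field of adapted frames on $\mathcal T$. Put $E=e(\mathbb V)$. The fibres of $\pi$ are tangent to $E^\perp=\bigcap\ell^\perp$, and are totally geodesic. Applied to the $E^\perp$-part of $\nabla_{e(v)}e(v')$, the observation shows that $E$ is integrable.

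Each $\ell^\perp$ is integrable and contains $\ker d\pi$, so it projects to $S$. Thus $d\pi\circ e$ preserves every $\xi^\perp$ and is a scalar $1/w$. Hence
$$g=g|_{E^\perp}+w^2\pi^*g_S.$$
For $v\in\xi(\ell)$, the field $V=w\,e(v)$ lifts a Killing field of $S$. Since $\ell^\perp$ is totally geodesic, $\mathcal L_Vg$ vanishes on $\ell^\perp$, which gives $Vw=0$. So $w$ is constant along $E$, and the metric is locally a warped product.

By the Gauss lemma, the distance to the zero section is constant along $E$. So each leaf of $E$ covers $S$ homothetically and is a plate with parameter $c/w$. All the claims now follow from connectedness of $M$. ∎

The formula for $\rho$ now defines a proper homomorphism on all of $\mathrm{Iso}(M,g)$.

If $c\ne0$, the fields $e(v)/c$ do not depend on the sign of $e$, because replacing $e$ by $-e$ changes the sign of $c$. They are global Killing fields forming a copy of $\mathfrak{sl}_2(\mathbb R)$. So the identity component of $\mathrm{Iso}(M,g)$ is noncompact, and Frances's theorem gives (S).

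## 8. Arithmeticity

Assume $c=0$. Replace $g|_E$ by a Riemannian metric. The foliation $E^\perp$ remains totally geodesic with integrable orthogonal, so the two foliations form a product on the universal cover [BH, Theorem A]. Thus
$$(\tilde M,\tilde g)=(N\times\mathbb V,\ g_N+w^2\langle\,,\rangle)$$
with $N$ complete Riemannian.

The isometries preserving both foliations form the group $L=(L_N\times\mathrm O(\mathbb V))\ltimes\mathbb V$. Here $L_N$ consists of the isometries of $N$ that multiply $w$ by a constant, and it acts on $\mathbb V$ by the inverse constants. Put $\Gamma=\pi_1(M)$ and $\tilde G=N_L(\Gamma)$. Then $\mathrm{Iso}(M,g)=\tilde G/\Gamma$, and $\rho$ is the projectivized linear part. The group $\Gamma$ has scalar linear parts.

Let $S=\overline{\Gamma\mathbb V}$, $R=S^\circ=R_N\ltimes\mathbb V$ and $\Gamma_0=\Gamma\cap R$. The group $S=\Gamma R$ acts properly on $\tilde M$, so $\Gamma_0$ is a cocompact lattice in $R$. Its projection to $R_N$ is dense.

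**Step 1: $R$ is abelian.** Compare [Ko] for a Riemannian analogue. The group $\Gamma_0$ has a finite generating set whose $R_N$-components are arbitrarily close to $1$. Scaling $\mathbb V$ is an automorphism of $R$, and moves these generators into a Zassenhaus neighbourhood. So $\Gamma_0$ is nilpotent.

A nilpotent group of homotheties and translations either consists of translations or fixes a point. Cocompactness excludes a fixed point in $\mathbb V$, so $R=R_N\times\mathbb V$. Then $[\Gamma_0,\Gamma_0]$ is a discrete subgroup of $R_N$. Hence small elements of a dense subgroup of $R_N$ commute, and $R$ is abelian.

So $\mathbb T=R/\Gamma_0$ is a torus in which $\mathbb V$ is dense. Its Lie algebra $\mathfrak r$ has a rational structure preserved by $\tilde G$, and no proper rational subspace contains $\mathbb V$. In particular $\rho(\tilde G)$ is countable. Being closed, it is discrete.

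**Step 2: the field and the form.** The normalizer $\mathcal N$ of $S$ in $L$ contains $\tilde G$ and $\mathrm O(\mathbb V)$. Since $S$ acts cocompactly on $N$, the group $\mathcal N/S\,\mathrm O(\mathbb V)$ is compact. It follows that:

* $\tilde G\cap\mathcal N^\circ$ has finite-index image in $\mathrm{Iso}(M,g)$;
* $\mathcal N^\circ$ has a Levi subgroup $\mathsf S=\mathsf K\times\mathrm{SO}^\circ(\mathbb V)$, with $\mathsf K\subset L_N$ compact;
* $[\mathcal N^\circ,\mathcal N^\circ]\subset\mathsf SR$.

Let $\Theta$ be a finite-index subgroup of the commutator group of $\tilde G\cap\mathcal N^\circ$, chosen so that its image in $\mathrm{GL}(\mathfrak r)$ has connected Zariski closure $\mathbf G$. The group $\mathbf G$ is defined over $\mathbb Q$. Its Lie algebra lies in that of $\mathrm{Ad}\,\mathsf S$ and projects onto $\mathfrak{so}(\mathbb V)$. So it equals $\mathfrak k'\oplus\mathfrak{so}(\mathbb V)$, where $\mathfrak k'$ is a subalgebra of the Lie algebra of $\mathrm{Ad}\,\mathsf K$.

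Thus $\mathfrak r$ is a semisimple $\mathbf G$-module in which $\mathbb V$ is absolutely irreducible and has multiplicity one. Some rational irreducible summand contains $\mathbb V$, so $\mathfrak r_{\mathbb Q}$ is irreducible. The maximal compact subgroup of $R$ defines a proper rational invariant subspace, so it is trivial. Hence $R\cong\mathfrak r$ acts freely on $\tilde M$, and $\dim\mathfrak r\le n+1$.

The division algebra $F=\mathrm{End}_{\mathbf G}(\mathfrak r_{\mathbb Q})$ acts on $\mathbb V$ by real scalars, so it is a number field in $\mathbb R$. Its eigenspaces in $\mathfrak r_{\mathbb C}$ are irreducible, and one of them is $\mathbb V_{\mathbb C}$. Therefore
$$\mathfrak r_{\mathbb Q}\cong F^{d+1},\qquad(d+1)[F:\mathbb Q]\le n+1 .$$

The invariant quadratic form on $\mathbb V$ is unique up to scale, so a multiple $q$ of it is defined over $F$. The Lie algebra of $\mathbf G$ contains $\mathfrak{so}(\mathbb V)$ and hence all its Galois conjugates. So $\mathbf G=\mathrm{Res}_{F/\mathbb Q}\mathrm{SO}(q)$. Compactness of $\mathfrak k'$ says that $(F,q)$ is admissible.

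**Step 3: a congruence subgroup acts.** The connected semisimple group $\mathsf S$ acts by conjugation on each coset of $R$ in $S$. This action is affine, so it has a fixed point by Whitehead's lemma. The fixed point is unique, since $\mathsf S$ fixes no nonzero vector of $R$. Hence $S=R\rtimes\Delta$, where $\Delta$ is the centralizer of $\mathsf S$ in $S$.

The subgroup $\Gamma/\Gamma_0\subset\mathbb T\rtimes\Delta$ is the graph of a cocycle. Let $z\in H^1(\Delta,\mathbb T)$ be its class. For $s\in\mathsf S$ normalizing $\Gamma_0$, the coset $sR$ meets $\tilde G$ if and only if $\mathrm{Ad}(s)z=z$. In particular $\mathrm{Ad}\,\Theta$ fixes $z$.

The $\mathbb Q$-algebra spanned by $\mathrm{Ad}\,\Theta$ is simple, since it acts faithfully and irreducibly. The elements $\mathrm{Ad}\,\theta-1$ span a nonzero ideal in it. Thus for some integer $m\ge1$,
$$m\cdot\mathrm{Id}=\sum_i a_i(\mathrm{Ad}\,\theta_i-1),\qquad a_i\in\mathbb Z,\ \theta_i\in\Theta,$$
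and so $mz=0$.

Let $A\in\mathbf G(\mathbb R)^\circ\subset\mathrm{Ad}\,\mathsf S$ preserve $\Gamma_0$ and act trivially on $\Gamma_0/m\Gamma_0$. Then $A-1=mA'$, where $A'$ is an endomorphism of $\mathbb T$ commuting with $\Delta$. Hence $Az=z$, and $A$ is induced by an element of $\tilde G$.

Since $\Gamma_0$ is commensurable with $\mathcal O_F^{d+1}$, the discrete group $\rho(\mathrm{Iso}(M,g))$ contains a principal congruence subgroup. By the Borel–Harish-Chandra theorem it is a lattice. This proves (A).

## 9. End of the proofs

The three cases are exclusive. The group is amenable only in case (E), and its identity component is noncompact in case (S) and compact in case (A).

For the converse, let $(F,q)$ be admissible and put $k=n+1-(d+1)[F:\mathbb Q]\ge0$. On the torus with period lattice $\mathcal O_F^{d+1}\oplus\mathbb Z^k$, take the flat metric
$$\sum_{\sigma:F\to\mathbb R}t_\sigma q^\sigma+t_0(x_1^2+\dots+x_k^2).$$
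Choose the coefficients linearly independent over the real algebraic numbers, with signs making the metric Lorentzian. An integral matrix preserving the sum preserves each term. So it preserves each summand of the decomposition, and is $F$-linear on $F^{d+1}$. The isometry group is therefore
$$\big(\mathrm O(q,\mathcal O_F)\times\mathrm O(k,\mathbb Z)\big)\ltimes\mathbb T^{n+1}.$$
This proves Theorem 1. ∎

*Proof of Corollary 2.* All three target groups embed as closed subgroups of $\mathrm O(1,n)$. Closed Euclidean groups are compactly generated by Lemma 4, and arithmetic lattices are finitely generated. This gives (1).

A discrete subgroup of $\mathrm O(1,n)$ without nonabelian free subgroups is virtually $\mathbb Z^a$ with $a\le n-1$. The same holds for its extensions with finite kernel. This gives (2).

For (3), apply the Tits alternative in characteristic zero to the image and to the compact kernel of the homomorphism in (1). ∎

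## References

[AH] S. Allout, M. Hanounah, *Completeness of compact locally symmetric Lorentz manifolds*, arXiv:2503.07843.

[AS] S. Adams, G. Stuck, *The isometry group of a compact Lorentz manifold I, II*, Invent. Math. 129 (1997).

[BH] R. Blumenthal, J. Hebda, *De Rham decomposition theorems for foliated manifolds*, Ann. Inst. Fourier 33 (1983).

[C] Y. Carrière, *Autour de la conjecture de L. Markus sur les variétés affines*, Invent. Math. 95 (1989).

[F] C. Frances, *Isometry group of Lorentz manifolds: a coarse perspective*, Geom. Funct. Anal. 31 (2021). Numbering follows arXiv:2102.09213.

[F3] C. Frances, *Lorentz dynamics on closed 3-manifolds*, Ann. H. Lebesgue 3 (2020).

[FG] D. Fried, W. Goldman, *Three-dimensional affine crystallographic groups*, Adv. Math. 47 (1983).

[GH] W. Goldman, M. Hirsch, *The radiance obstruction and parallel forms on affine manifolds*, Trans. Amer. Math. Soc. 286 (1984).

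[Gr] M. Gromov, *Rigid transformations groups*, in Géométrie différentielle, Hermann, 1988.

[Ho] C. Houghton, *Ends of locally compact groups and their coset spaces*, J. Austral. Math. Soc. 17 (1974).

[Kl] B. Klingler, *Complétude des variétés lorentziennes à courbure constante*, Math. Ann. 306 (1996).

[Ko] M. Kourganoff, *Similarity structures and de Rham decomposition*, Math. Ann. 373 (2019).

[Mo] P. Molino, *Riemannian Foliations*, Birkhäuser, 1988.

[PZ] P. Piccione, A. Zeghib, *On the isometry group and the geometric structure of compact stationary Lorentzian manifolds*, arXiv:1002.0814.

[R] M. S. Raghunathan, *Discrete Subgroups of Lie Groups*, Springer, 1972.

[T] R. Tessera, *On coarse embeddings of amenable groups into hyperbolic graphs*, arXiv:2010.07205.

[vdD] L. van den Dries, *Tame Topology and O-minimal Structures*, Cambridge University Press, 1998.

[W] A. Wilkie, *Model completeness results for expansions of the ordered field of real numbers by restricted Pfaffian functions and the exponential function*, J. Amer. Math. Soc. 9 (1996).

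[Z1] A. Zeghib, *The identity component of the isometry group of a compact Lorentz manifold*, Duke Math. J. 92 (1998).

[Z2] A. Zeghib, *Isometry groups and geodesic foliations of Lorentz manifolds, Part I*, Geom. Funct. Anal. 9 (1999).

[Zi] R. Zimmer, *On the automorphism group of a compact Lorentz manifold and other geometric manifolds*, Invent. Math. 83 (1986).
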